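\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{\C{\mathbb P}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\G}{{\mathbf G}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dcal}{\mathcal{D}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\pcal}{\mathcal{P}}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ac}{{\operatorname{ac}}}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{{\operatorname{Re}\,}}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\title{Local limits of hypersurfaces on complex manifolds}
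\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the local statistics, at the scale $N^{-1/2}$, of zero sets of holomorphic sections of the $N$-th powers of an ample line bundle. In particular, every ergodic stationary random divisor in $\C^m$ of admissible intensity is a local limit of smooth hypersurfaces of $\CP^m$, while some mixtures with the correct mean are not. We also show that a complex varifold of codimension one is a limit of normalized smooth hypersurfaces exactly when its current is closed and lies in the class of the line bundle.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the fine structure of algebraic hypersurfaces of large degree. Given an ample line bundle $L$ over a projective manifold $M$ of dimension $m\ge2$, we ask which asymptotic statistics can be attained by divisors $Z\in|L^N|$ as $N\to\infty$. For the currents $\frac1NZ$ the answer is classical. By Demailly's approximation theorem \cite{De1} and its variants \cite{DS,Gu}, every closed positive $(1,1)$-current in $c_1(L)$ is a limit, and random sections produce the curvature form \cite{SZ}. But the limit current forgets the shape of $Z$ at its natural length scale $N^{-1/2}$, and it forgets how the tangent planes of $Z$ are distributed.

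Two kinds of results are known about these finer statistics. For Gaussian random sections, Bleher, Shiffman and Zelditch \cite{BSZ} showed that the rescaled zeros have one universal limit, the zero set of the Bargmann--Fock Gaussian entire function. In another direction, peak section methods such as those of Donaldson \cite{Do} and Gayet--Welschinger \cite{GW} can force a given local pattern to occur with positive density. For example, Ancona and Gayet \cite{AG} obtain plane curves with a positive fraction of their area in a given range of curvature. That method does not prescribe the rest of the hypersurface.

We solve both inverse problems here: we determine all local limits of hypersurfaces (Theorem \ref{main}) and all limit distributions of their tangent planes (Theorem \ref{varifold}).

To state the results, we give $L$ a Hermitian metric with positive curvature form $\om\in c_1(L)$, and we let $dv$ be the probability measure proportional to $\om^m$. We fix finitely many disjoint open sets $U_i$, with boundaries of measure zero, whose closures cover $M$. Each $\overline U_i$ is to lie in a coordinate ball $W_i$ whose coordinates extend past $\overline W_i$. For $x\in U_i$ we use these coordinates to identify $T_xM$ with $\C^m$. For $Z\in|L^N|$, we put
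$$Z^x:=\sqrt N\,\big((Z\cap W_i)-x\big).$$
We regard $Z^x$ as an element of the Polish space $\pcal$ of positive $(1,1)$-currents on $\C^m$, with the weak topology. The local statistics of $Z$ are recorded by the probability measure
$$\La_Z:=\text{law of $(x,Z^x)$ on $M\times\pcal$},\qquad x\sim dv .$$
A {\it local limit\/} is a weak limit of measures $\La_Z$ with $N\to\infty$. This is the notion of convergence of Benjamini and Schramm \cite{BS}, with the base point retained as in the tagged empirical fields of \cite{LS}. A change of charts acts on local limits by the derivatives of the transition maps.

Let $\dcal\subset\pcal$ be the set of effective divisors on $\C^m$, including $0$. Let $\hcal$ be the cone of semipositive $(1,1)$-forms with constant coefficients. A {\it stationary field\/} is the law $\La$ of a pair $(x,D)\in M\times\dcal$ such that $x\sim dv$, the conditional law of $D$ given $x$ is translation invariant, and $D$ has finite expected area in the unit ball. By the ergodic theorem, $D$ almost surely has an {\it intensity\/}
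\begin{equation}\label{intensity}
\theta(D):=\lim_{R\to\infty}R^{-2}\,[R^{-1}D]\ \in\hcal .
\end{equation}
Our main result says that the intensity carries the only obstruction.

\begin{theo}\label{main}
Let $\La$ be a probability measure on $M\times\pcal$, and let $T\in c_1(L)$ be a closed positive current. The following are equivalent.
\begin{enumerate}
\item[(a)] There are $N_j\to\infty$ and $Z_j\in|L^{N_j}|$ with $\La_{Z_j}\to\La$ and $\frac1{N_j}Z_j\to T$.
\item[(b)] $\La$ is a stationary field, and there are K\"ahler forms $\al_j\in c_1(L)$ such that $\al_j\to T$ weakly and $(x,\al_j(x))$ converges in law to $(x,\theta(D))$.
\item[(c)] There are smooth connected hypersurfaces $Z_N\in|L^N|$, for all large $N$, with $\La_{Z_N}\to\La$ and $\frac1NZ_N\to T$.
\end{enumerate}
\end{theo}

We then call the pair $(\La,T)$ {\it realizable\/}. For ergodic fields, condition (b) is a pointwise inequality. We write $T_\ac$ for the absolutely continuous part of $T$.

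\begin{cor}\label{ergodic}
Let $\La$ be a stationary field. If $\theta(D)\le T_\ac(x)$ almost surely, then $(\La,T)$ is realizable. Conversely, if $(\La,T)$ is realizable, then $\E(\theta(D)\,|\,x)\le T_\ac(x)$ almost everywhere. In particular, if $D$ is ergodic given $x$, then $(\La,T)$ is realizable if and only if $\theta(D)\le T_\ac(x)$ almost surely.
\end{cor}

For instance, there are equidistributed smooth hypersurfaces in $\CP^m$ that look, near most points, like a linear image of the theta divisor of any given principally polarized abelian variety. There are others that look like a Poisson arrangement of hyperplanes. The pattern may vary measurably with the point.

Without ergodicity, the correct mean is not enough. Let $\La_0$ be the field with $D=0$.

\begin{cor}\label{mixture}
Let $\la\ge1$ and $0\le p\le1$, and let $\La$ be a stationary field with $\theta(D)=\la\,\om(x)$ almost surely. Then $p\La+(1-p)\La_0$ is a local limit if and only if $p\le\la^{-m}$.
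\end{cor}

Taking $\la>1$ and $p=1/\la$, we get a stationary field with mean $\om$ that is not a local limit.

Our next application concerns the translation action on spaces of subvarieties of $\C^m$, whose study was begun by Gromov \cite{Gr}. It is the analogue for divisors of the finite approximation property asked about for graphs by Aldous and Lyons \cite{AL}. A {\it periodic\/} random divisor is a uniformly distributed translate of a divisor invariant under a lattice in $\C^m$.

\begin{cor}\label{periodic}
Every stationary random divisor in $\C^m$ with locally finite expected area is a limit in law of smooth periodic random divisors. If its intensity is almost surely constant, the intensities can be made to converge as well.
\end{cor}

We now turn to tangent planes. Let $\G\to M$ be the bundle of complex hyperplanes in $TM$. By a {\it varifold\/} we mean a finite positive measure $V$ on $\G$. Its current $T_V$ is given by
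$$(T_V,\phi)=\int_\G\phi(H)\,dV(x,H),$$
where $\phi(H)$ is the value of the $(m-1,m-1)$-form $\phi$ on the unit $(2m-2)$-vector of $H$. A divisor $Z$ defines a varifold $V_Z$, the image of its area measure under $y\mapsto T_yZ$. Its current is $Z$.

\begin{theo}\label{varifold}
A varifold $V$ is a weak limit of varifolds $\frac1NV_Z$, with $Z\in|L^N|$ and $N\to\infty$, if and only if $T_V$ is closed and lies in $c_1(L)$. In that case $\frac1NV_{Z_N}\to V$ for a sequence of smooth connected hypersurfaces $Z_N\in|L^N|$, defined for all large $N$.
\end{theo}

For example, given any measurable pair of orthogonal line fields on $\CP^2$, there are equidistributed smooth curves whose tangent lines concentrate on these two fields. No integrability is needed. The theorem also solves the asymptotic minimal area problem for an arbitrary integrand.

\begin{cor}\label{calibration}
For every continuous function $\Phi:\G\to{\mathbb R}$,
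$$\lim_{N\to\infty}\ \inf_{Z}\ \frac1N\int_Z\Phi(y,T_yZ)\,dA(y)=\sup_\phi\int_M\om\wedge\phi .$$
Here $Z$ runs over the smooth members of $|L^N|$, and $\phi$ runs over the smooth real $(m-1,m-1)$-forms with $dd^c\phi=0$ and $\phi(H)\le\Phi(x,H)$ on $\G$.
\end{cor}

\begin{rem}
We have not seen these two inverse problems stated in print in this generality. Our results are limited to hypersurfaces; in higher codimension even the approximation of currents can fail \cite{BH}. Condition (b) involves no divisors and describes a class of Young measures in the spirit of \cite{KP}. We make it explicit only in the cases of Corollaries \ref{ergodic} and \ref{mixture}.
\end{rem}

The construction is given in \S\ref{s-construction}. Theorem \ref{main} and its corollaries are proved in \S\ref{s-limits}, and Theorem \ref{varifold} and Corollary \ref{calibration} in \S\ref{s-tangent}.

\section{Zero currents and stationary divisors}\label{s-background}

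This section collects standard facts and derives the first restrictions on local limits. We write $dd^c=\frac i\pi\partial\dbar$, so that $Z_f=dd^c\log|f|$ is the zero divisor of a holomorphic function $f$. We fix a smooth radial probability density $\rho$ supported in the unit ball of $\C^m$, and we let $\rho_R(z)=R^{-2m}\rho(z/R)$. Convolution acts on the coefficients of a current. On $U_i$ it is taken in the coordinates of $W_i$.

\begin{lem}\label{potential}
Let $S_j\to S=dd^cu$ be closed positive $(1,1)$-currents on a ball $B$, and let $B'\Subset B$ be a smaller ball. Then on $B'$ we can write $S_j=dd^cu_j$ with $u_j\to u$ in $L^1_{\rm loc}$. If $n_jS_j$ is a divisor, then $u_j=\frac1{n_j}\log|f_j|$ with $f_j$ holomorphic. If moreover $n_j=1$, then a subsequence of $f_j$ converges locally uniformly to some $f\not\equiv0$, and $S=Z_f$ on $B'$.
\end{lem}

\begin{proof}
Cut off the trace measures of the $S_j$ outside a neighborhood of $\overline{B'}$, and let $w_j$ be their Newtonian potentials. These converge in $L^1_{\rm loc}$. Near $\overline{B'}$, the closed forms $S_j-dd^cw_j$ have harmonic coefficients, so they converge smoothly. The Poincar\'e lemma gives them convergent potentials, and adding a fixed pluriharmonic function makes the limit equal to $u$. The second assertion holds because a pluriharmonic function on a ball is the real part of a holomorphic function. The third follows from Montel's theorem.
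\end{proof}

Let $\La$ be a stationary field. We use Wiener's ergodic theorem for dilates of boxes (see \cite[\S6.2]{Kr}). It shows that almost every $D$ is {\it generic\/} in the following sense: the limit \eqref{intensity} exists, and there is a probability measure $\nu_D$ on $\dcal$ such that
\begin{equation}\label{generic}
\lim_{R\to\infty}\int_{\C^m}\chi(y)\,g(D-Ry)\,dy=\nu_D(g)\int_{\C^m}\chi(y)\,dy
\end{equation}
for all compactly supported continuous $\chi$ and all bounded continuous $g$. Furthermore,
\begin{equation}\label{mean}
\E\big(\nu_D(g)\,|\,x\big)=\E\big(g(D)\,|\,x\big),\qquad \E\big(\theta(D)\,|\,x\big)=\E\big((D*\rho)(0)\,|\,x\big).
\end{equation}
By \eqref{intensity}, $(D*\rho_R)(0)\to\theta(D)$ almost surely. The intensity is translation invariant and additive, and $\theta(tD)=t^{-2}\theta(D)$.

Poisson processes supply divisors of any intensity. For a complex hyperplane $H\subset\C^m$, the current $\beta_H=\int_{H^\perp}[H+t]\,dt$ is a constant form of rank one. Let $\sigma$ be a finite measure on the set of hyperplanes through $0$. Let $\Pi_\sigma$ be the sum of the hyperplanes $H+t$ over a Poisson process of intensity $\sigma(dH)\,dt$. This divisor is stationary, and $(\Pi_\sigma*\rho_R)(0)$ has variance $O(R^{-2})$. Hence $\theta(\Pi_\sigma)=\int\beta_H\,d\sigma$ almost surely. For $\beta\in\hcal$, we let $\Pi(\beta)$ be the process of intensity $\beta$ given by a measurably chosen spectral decomposition of $\beta$.

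\begin{lem}\label{necessary}
Suppose that $Z_j\in|L^{N_j}|$, $N_j\to\infty$ and $\frac1{N_j}Z_j\to T$. Then the measures $\La_{Z_j}$ are tight. Every limit point is a stationary field with $\E(\theta(D)\,|\,x)\le T_\ac(x)$ almost everywhere.
\end{lem}

\begin{proof}
For $Z\in|L^N|$, fixed $R$ and large $N$, we have
\begin{equation}\label{scaling}
(Z^x*\rho_R)(0)=\Big(\frac1NZ*\rho_{R/\sqrt N}\Big)(x).
\end{equation}
The mass of $\frac1NZ$ depends only on $c_1(L)$. So the expected mass of $Z^x$ in each ball is bounded, which gives tightness. By Lemma \ref{potential}, the currents that are divisors on a given ball form a closed set. Thus limit points are carried by $M\times\dcal$.

Translating $Z^x$ by $-y$ amounts to replacing $x$ with $x+y/\sqrt N$, which gives stationarity. Finally, pair \eqref{scaling}, for $R=1$, with a positive test form supported in $U_i$. Fatou's lemma and \eqref{mean} give $\E(\theta(D)\,|\,x)\le T$ as currents on $U_i$. They also show that the expected area is finite.
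\end{proof}

All the weak topologies that we use are metrizable on the sets in question. By a diagonal argument, the pairs $(\La,T)$ satisfying condition (c) therefore form a closed set. The same is true of the varifolds satisfying the last assertion of Theorem \ref{varifold}.

\section{The construction}\label{s-construction}

Here we prove the special case of Theorem \ref{main} from which the general case will be deduced.

\begin{prop}\label{core}
Let $\al\in c_1(L)$ be a K\"ahler form, and let $\La$ be a stationary field with $\theta(D)=\al(x)$ almost surely. Then $(\La,\al)$ satisfies condition {\rm(c)}.
\end{prop}

The idea is to cut $M$ into small cubes, independent of $N$, and to place one rescaled sample of $D$ in each cube. The defining functions of the samples can be approximated by a global section with an exponentially small error. By the ergodic theorem they are not exponentially small at most points, so the error is invisible there.

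The first lemma is an application of H\"ormander's estimate with a modified weight, of the kind used in \cite{DS,Gu}. It requires no convexity of $K$.

\begin{lem}\label{gluing}
Let $h$ be a smooth metric on $L$ with positive curvature. Let $\Om\subset M$ be open and $K\subset\Om$ compact. Suppose that $f_N\in H^0(\Om,L^N)$ and that $|f_N|_h\le e^{o(N)}$ uniformly on compact subsets of $\Om$. Then there are $c>0$ and, for all large $N$, sections $s_N\in H^0(M,L^N)$ with smooth connected zero divisors such that
$$\sup_K|s_N-f_N|_h\le e^{-cN}.$$
\end{lem}

\begin{proof}
Choose nonnegative cutoff functions $\chi_1,\chi_2$ supported in $\Om$, with $\chi_1=1$ near $K$ and $\chi_2=1$ near the support of $\chi_1$. For small $t>0$, the metric $he^{2t\chi_1}$ still has positive curvature. For large $N$, H\"ormander's estimate \cite[Ch.~VIII]{De2} gives a solution of $\dbar u_N=f_N\dbar\chi_2$ with
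$$\int_M|u_N|_h^2\,e^{2Nt\chi_1}\,dv\le C\int_M|f_N\dbar\chi_2|_h^2\,dv\le e^{o(N)}.$$
We have used that $\chi_1=0$ on the support of $\dbar\chi_2$.

Near $K$, the section $u_N$ is holomorphic and $\chi_1=1$. The sub-mean value inequality on balls of radius $1/N$ then gives $\sup_K|u_N|_h\le e^{-Nt+o(N)}$. Take $s_N=\chi_2f_N-u_N$ and $c=t/2$. By Bertini's theorem, an arbitrarily small perturbation makes the zero divisor smooth. It is connected because $L$ is ample and $m\ge2$.
\end{proof}

In the next lemma, $d$ is a metric for the topology of $\pcal$, and $Z^x_f=\sqrt N(Z_f-x)$.

\begin{lem}\label{stability}
Let $f_N,s_N$ be holomorphic on an open set $\Om\subset\C^m$, let $\psi$ be continuous on $\Om$, and let $c>0$. Suppose that
$$\tfrac1N\log|f_N|\to\psi\ \text{ in }L^1_{\rm loc}(\Om),\qquad|s_N-f_N|\le e^{N(\psi-c)}\ \text{ on }\Om .$$
Then $d(Z^x_{s_N},Z^x_{f_N})\to0$ in measure on compact subsets of $\Om$.
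\end{lem}

\begin{proof}
Fix a compact set $K\subset\Om$. By Hartogs' lemma, $|f_N|\le e^{N\psi+o(N)}$ uniformly near $K$. By the $L^1$ convergence, there are $\ep_N\to0$ such that
\begin{equation}\label{lower}
|f_N(x)|\ge e^{N(\psi(x)-\ep_N)}
\end{equation}
outside a subset of $K$ of measure $o(1)$. The currents $\frac1NZ_{f_N}$ have bounded mass near $K$. So by \eqref{scaling}, the laws of $Z^x_{f_N}$, $x\in K$, are tight.

If the lemma fails, we can therefore find points $x_N\in K$, along a subsequence, such that \eqref{lower} holds at $x_N$, the currents $Z_{f_N}^{x_N}$ converge to some $D\in\dcal$, and $Z_{s_N}^{x_N}$ stays away from $D$. Put
$$F_N(z)=e^{-N\psi(x_N)}f_N\big(x_N+z/\sqrt N\big),$$
and define $S_N$ from $s_N$ in the same way. Fix $R\ge1$. On the ball $B(0,4R)$ we have
\begin{equation}\label{bounds}
|F_N|\le e^{o(N)},\qquad|F_N(0)|\ge e^{-o(N)},\qquad|S_N-F_N|\le e^{-cN+o(N)}.
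\end{equation}
By Lemma \ref{potential}, after passing to a subsequence we can write $F_N=g_Ne^{H_N}$ on this ball. Here $g_N,H_N$ are holomorphic, $g_N\to g$ locally uniformly, and $Z_g=D$.

The function $\Re H_N=\log|F_N|-\log|g_N|$ is harmonic, and $\log|g_N|$ is bounded in $L^1_{\rm loc}$. Averaging over balls of radius $R$ gives $\Re H_N\le o(N)$ on $B(0,2R)$. Since $g_N(0)$ is bounded, $\Re H_N(0)\ge-o(N)$. Harnack's inequality now shows that $\Re H_N=o(N)$ uniformly on $B(0,R)$. By \eqref{bounds},
$$S_Ne^{-H_N}=g_N+O\big(e^{-cN+o(N)}\big)\to g\qquad\text{on }B(0,R).$$
Hence $Z^{x_N}_{s_N}\to D$ on $B(0,R)$. Letting $R\to\infty$ along a diagonal subsequence, we reach a contradiction.
\end{proof}

For small $r>0$, let $Q_1,\dots,Q_n$ be the closed cubes of the coordinate grids of mesh $r$ that lie in the sets $U_i$. Their total volume tends to $1$ as $r\to0$. Given $0<\eta<\frac12$, let $Q_a'$ and $Q''_a$ be the concentric open cubes of sides $(1-\eta)r$ and $(1-2\eta)r$.

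\begin{lem}\label{flat}
Let $\al\in c_1(L)$ be a K\"ahler form. If $r$ is small enough, then for any points $x_a\in Q_a$ there is a K\"ahler form $\al'\in c_1(L)$ that equals the constant form $\al(x_a)$ on each $Q_a'$ and satisfies $|\al'-\al|\le Cr/\eta^2$.
\end{lem}

\begin{proof}
Let $e_a$ be the remainder in the second order Taylor expansion at $x_a$ of a local potential of $\al$. Then $|\nabla^ke_a|\le Cr^{3-k}$ on $Q_a$ for $k\le2$. Choose cutoffs $\kappa_a$ supported in the interior of $Q_a$, equal to $1$ on $Q'_a$, with $|\nabla^k\kappa_a|\le C(\eta r)^{-k}$. Put $\al'=\al-\sum_add^c(\kappa_ae_a)$.
\end{proof}

\noindent{\it Proof of Proposition \ref{core}:\/}
Weak convergence on $M\times\pcal$ is determined by countably many continuous functions $F(x,D)=\chi(x)g(D)$ with $|\chi|,|g|\le1$. Fix finitely many of them, and fix $\eta$. We shall find smooth connected $Z_N\in|L^N|$ such that, for each of these functions,
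\begin{equation}\label{goal}
\limsup_{N\to\infty}\big|\La_{Z_N}(F)-\La(F)\big|\le C\eta ,
\end{equation}
with $C$ independent of $\eta$ and $F$. A diagonal argument then gives $\La_{Z_N}\to\La$. By Lemma \ref{necessary}, each limit point $T$ of $\frac1NZ_N$ satisfies $T\ge\al$. Since $T$ and $\al$ are cohomologous, $T=\al$. So it suffices to prove \eqref{goal}.

We first choose the samples. Let $(x_a,D_a)$, $1\le a\le n$, be independent, with law $\La$ conditioned on $x\in Q_a$. Consider
$$X_F=\sum_av(Q_a)\,\chi(x_a)\,\nu_{D_a}(g).$$
By \eqref{mean}, $\E X_F$ is the integral of $F$ with respect to $\La$ over $(\bigcup Q_a)\times\dcal$. The variance of $X_F$ is at most $\max_av(Q_a)$. So for small $r$, Chebyshev's inequality provides a choice such that $|X_F-\La(F)|\le\eta$ for all our functions, each $D_a$ is generic, and $\theta(D_a)=\al(x_a)$. We take $r$ so small that Lemma \ref{flat} applies and that each $\chi$ varies by less than $\eta$ on each cube.

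Let $h$ be a metric on $L$ whose curvature is the form $\al'$ of Lemma \ref{flat}. On $Q'_a$, choose a holomorphic frame of $L$ with norm $e^{-\psi_a}$, where $\psi_a$ is a quadratic polynomial and $dd^c\psi_a=\al(x_a)$. By \eqref{intensity},
$$\frac1N\big[x_a+N^{-1/2}D_a\big]\to\al(x_a)\qquad\text{on }\C^m .$$
Lemma \ref{potential} gives defining functions $f_{a,N}$ of the divisors $x_a+N^{-1/2}D_a$ on $Q'_a$ such that $\frac1N\log|f_{a,N}|\to\psi_a$ in $L^1_{\rm loc}$.

Together these functions define a section $f_N$ of $L^N$ over $\Om=\bigcup Q_a'$. By Hartogs' lemma, it satisfies the hypothesis of Lemma \ref{gluing}. We apply that lemma with $K$ a compact neighborhood of $\bigcup\overline{Q''_a}$, and we let $Z_N$ be the zero divisor of $s_N$. Lemma \ref{stability} shows that
$$d\big(Z_N^x,\ D_a-\sqrt N(x-x_a)\big)\to0\qquad\text{in measure on }Q''_a .$$
By \eqref{generic} with $R=\sqrt N$, the restriction of $\La_{Z_N}$ to $Q_a''\times\pcal$ therefore converges to $v|_{Q''_a}\otimes\nu_{D_a}$. The cubes $Q''_a$ miss only a fraction $O(\eta)$ of the volume. Hence $\La_{Z_N}(F)=X_F+O(\eta)$ for large $N$, which proves \eqref{goal}.\qed

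\section{Characterization of the local limits}\label{s-limits}

To pass from divisors to K\"ahler forms, we need a global smoothing that agrees with convolution at most points. We adapt the patching argument of B\l ocki and Ko\l odziej \cite{BK}. Truncating after the convolution removes the need for a hypothesis on Lelong numbers.

\begin{lem}\label{smoothing}
Let $T_j\to T$ be closed positive currents in $c_1(L)$, and let $\de_j\to0$. Then there are K\"ahler forms $\al_j\in c_1(L)$ such that $\al_j\to T$ weakly and $\al_j-T_j*\rho_{\de_j}\to0$ in measure.
\end{lem}

\begin{proof}
Write $T_j=\om+dd^c\phi_j$ with $\sup\phi_j=0$. Then $\phi_j\to\phi$ in $L^1$, where $T=\om+dd^c\phi$. Let $\phi_{j,i}=\phi_j*\rho_{\de_j}$ in the coordinates of $W_i$. Then
$$\om+dd^c\phi_{j,i}=T_j*\rho_{\de_j}+O(\de_j)\qquad\text{on }W_i .$$
We claim that for each $c>0$,
\begin{equation}\label{overlap}
\max(\phi_{j,i},-c)-\max(\phi_{j,k},-c)\to0\qquad\text{uniformly on }W_i\cap W_k .
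\end{equation}

To see this, write $\de=\de_j$, and suppose that $\phi_{j,i}(x)\ge-c$. We work in the coordinates of $W_i$. Let $u$ be the sum of $\phi_j$ and a fixed smooth potential of $\om$. The averaging kernel of the chart $W_k$ at $x$ has density $O(\de^{-2m})$ and is supported in a ball $B(x,A\de)$, with $A$ a fixed constant.

Let $\mu(t)$ be the maximum of $u$ on $\overline B(x,t)$. It is increasing and convex in $\log t$, it is bounded above at a fixed radius, and $\mu(\de)\ge-c-C$. Hence
$$\ep_j:=\mu\big((A+2)\de\big)-\mu(\de)=O\big(1/|\log\de|\big),$$
uniformly in $x$. Choose $y\in\overline B(x,\de)$ with $u(y)=\mu(\de)$. The function $\mu((A+2)\de)-u$ is nonnegative and superharmonic on $B(y,(A+1)\de)$, and equals $\ep_j$ at $y$. Its mean over this ball, which contains $B(x,A\de)$, is at most $\ep_j$. So its average against the kernel of $W_k$ is $O(\ep_j)$. It follows that $\phi_{j,k}(x)\ge\phi_{j,i}(x)-o(1)$. Exchanging $i$ and $k$ gives \eqref{overlap}.

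Now fix $0<\eta<\frac13$. Take compact sets $K_i\subset U_i$ of total volume greater than $1-\eta$. Choose smooth functions $b_i:M\to[-1,1]$ such that
\begin{itemize}
\item $b_i=1$ on $K_i$, and $b_i\ge0$ on $\overline U_i$;
\item $b_i\le0$ on $K_k$ for $k\ne i$, and $b_i=-1$ off a compact subset of $W_i$.
\end{itemize}
Choose $0<\ep<\eta$ with $-\eta\om\le\ep\,dd^cb_i\le\eta\om$. Choose $c$ so large that $v\{\phi<-c+2\}<\eta$ and $\|\max(\phi,-c)-\phi\|_{L^1}<\eta$. Let $w_j$ be the regularized maximum \cite[I.5.18]{De2}, with parameter $\ep/8$, of all the functions
$$\phi_{j,i}+\ep b_i\ \ (\text{on }W_i),\qquad-c+\ep b_i\ \ (\text{on }M).$$

Let $j$ be large. By \eqref{overlap}, near $\partial W_i$ the function $\phi_{j,i}+\ep b_i$ is at least $\ep/2$ below the maximum, so it does not contribute there. Thus $w_j$ is smooth on $M$, and $\om+dd^cw_j\ge-2\eta\om$. Consequently
$$\al_j:=\om+(1-3\eta)\,dd^cw_j$$
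is a K\"ahler form. By \eqref{overlap} again, $w_j=\phi_{j,i}+\ep b_i$ near every point of $K_i$ at which $\phi_{j,i}>-c+1$. Therefore
$$\al_j=(1-3\eta)\,T_j*\rho_{\de_j}+O(\eta)$$
outside a set of volume $3\eta$. Also $|w_j-\max(\phi_{j,i},-c)|\le2\ep$ on $W_i$, so $\limsup_j\|w_j-\phi\|_{L^1}\le3\eta$. Since the forms $T_j*\rho_{\de_j}$ are bounded in $L^1$, the lemma follows by letting $\eta\to0$ slowly with $j$.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}:\/}
Clearly (c) implies (a).

Assume (a). By Lemma \ref{necessary}, $\La$ is a stationary field. Fix $R$, and apply Lemma \ref{smoothing} with $T_j=\frac1{N_j}Z_j$ and $\de_j=R/\sqrt{N_j}$. We obtain K\"ahler forms $\al_j^R\to T$. By \eqref{scaling}, $(x,\al^R_j(x))$ converges in law to $(x,(D*\rho_R)(0))$. As $R\to\infty$, the latter converges almost surely to $(x,\theta(D))$. A diagonal sequence satisfies (b).

Assume (b). By Skorokhod's theorem, there are random variables $x_j\sim dv$ and $(x,\beta)$ on one probability space such that $(x_j,\al_j(x_j))\to(x,\beta)$ almost surely, and $(x,\beta)$ has the law of $(x,\theta(D))$. Given these variables, choose $D$ according to $\La$ conditioned on $x$ and on $\theta(D)=\beta$. This conditional law is translation invariant, because $\theta$ is.

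Fix $0<\eta<1$, and put $\al'_j=(1-\eta)\al_j+\eta\om$. With probability tending to $1$ as $j\to\infty$, the form
$$\gamma_j:=\al'_j(x_j)-(1-\eta)\beta=(1-\eta)\big(\al_j(x_j)-\beta\big)+\eta\,\om(x_j)$$
satisfies $0\le\gamma_j\le2\eta\,\om(x_j)$. On this event we let
$$D_j=(1-\eta)^{-1/2}D+\Pi(\gamma_j),$$
and on its complement we let $D_j=\Pi(\al'_j(x_j))$. The Poisson processes are taken conditionally independent of $D$.

The law $\La_{j,\eta}$ of $(x_j,D_j)$ is a stationary field of intensity $\al'_j(x_j)$. By Proposition \ref{core}, $(\La_{j,\eta},\al_j')$ satisfies (c). The summand $\Pi(\gamma_j)$ has expected area $O(\eta)$ in each fixed ball. Letting $j\to\infty$ and then $\eta\to0$, we get $(\La_{j,\eta},\al'_j)\to(\La,T)$. Since (c) is a closed condition, it holds for $(\La,T)$.\qed

\bigskip\noindent{\it Proof of Corollary \ref{ergodic}:\/}
The converse is part of Lemma \ref{necessary}. For the direct statement, apply Lemma \ref{smoothing} with $T_j=T$. Since $T*\rho_\de\to T_\ac$ almost everywhere, we obtain K\"ahler forms with
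\begin{equation}\label{acpart}
\al_j\to T\ \text{ weakly},\qquad\al_j\to T_\ac\ \text{ in measure}.
\end{equation}
So (b) holds whenever $\theta(D)=T_\ac(x)$ almost surely. If only $\theta(D)\le T_\ac(x)$, we replace $D$ with
$$D+k\,\Pi\big(k^{-1}(T_\ac(x)-\theta(D))\big),$$
which has intensity $T_\ac(x)$. As $k\to\infty$, the added hyperplanes miss any given ball with probability tending to $1$. These fields therefore converge to $\La$, and $(\La,T)$ is realizable. In the ergodic case $\theta(D)$ is a function of $x$, so the two conditions coincide.\qed

\bigskip\noindent{\it Proof of Corollary \ref{mixture}:\/}
A K\"ahler form $\al\in c_1(L)$ satisfies $\int(\al^m/\om^m)\,dv=1$. By (b) and Fatou's lemma, every local limit satisfies
$$\E\big(\theta(D)^m/\om(x)^m\big)\le1 .$$
For our mixture this reads $p\la^m\le1$.

Suppose conversely that $p\le\la^{-m}$. Let $\om'$ be the form given by Lemma \ref{flat} for $\al=\om$. Fill all but a fraction $\eta$ of each $Q_a'$ with finitely many disjoint closed balls of the flat metric $\om'$. In suitable affine coordinates, such a ball is $\{|z|\le1\}$, and $\om'$ is a multiple of $dd^c|z|^2$ there. Replace the potential $|z|^2$ on the ball with
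$$u(z)=\begin{cases}\la|z|^2-\log\la,&|z|^2\le1/\la,\\ 1+\log|z|^2,&1/\la\le|z|^2\le1 .\end{cases}$$
Extended by $|z|^2$, this is a convex increasing function of $\log|z|^2$, so it is plurisubharmonic. We obtain a closed positive current $T\in c_1(L)$ that equals $\la\om'$ on a fraction $\la^{-m}$ of each ball.

Choose a subset $E$ of this region that occupies a fraction $p$ of each ball. For $x\in E$ use the divisor $(1+\eta)D$, and for $x\notin E$ use $0$. When $r$ is small, $(1+\eta)^{-2}\om\le\om'$, so this field is a local limit by Corollary \ref{ergodic}. As $\eta,r\to0$, the indicator function of $E$ tends to $p$ weak$^*$ in $L^\infty$. The fields thus converge to $p\La+(1-p)\La_0$, which is then a local limit too.\qed

\bigskip\noindent{\it Proof of Corollary \ref{periodic}:\/}
Let $\om$ be a positive constant form whose Hermitian matrix has entries in ${\mathbb Q}(i)$, and suppose first that $\theta(D)\le\om$ almost surely. For a suitable integer $k$, the form $\om$ is the curvature of an ample line bundle on $M=\C^m/k\Z[i]^m$. Apply Corollary \ref{ergodic} with $T=\om$ and with $D$ independent of $x$. Let $\widetilde Z_N\subset\C^m$ be the lifts of the resulting hypersurfaces. Then the divisors $\sqrt N(\widetilde Z_N-x)$ are smooth and periodic, have intensity $\om$, and converge in law to $D$.

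If $\theta(D)$ is constant, we can take $\om$ arbitrarily close to it. In general, we replace $D$ with $0$ on the event that $\theta(D)\not\le l\om$, and we let the integer $l$ tend to infinity.\qed

\section{Convergence of tangent planes}\label{s-tangent}

In this last section we deduce Theorem \ref{varifold} from Proposition \ref{core}. The projection of a varifold $V$ to $M$ is the trace measure of $T_V$, and the density of $T_V$ at $x$ is the average of the rank one forms attached to the hyperplanes over $x$. Forms of rank one span extreme rays of $\hcal$. So if the density of a positive current $S$ has rank one almost everywhere for its trace measure, there is exactly one varifold with current $S$. We need this in two cases.

\begin{lem}\label{unique}
Let $S$ be a divisor, or the singular part of a closed positive $(1,1)$-current $T$. Then there is exactly one varifold with current $S$.
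\end{lem}

\begin{proof}
A divisor has density of rank one at its regular points. For the second case we use the theorem of De Philippis and Rindler \cite[Th.~1.1]{DR}. It states that if a vector measure satisfies a linear differential system with constant coefficients, then at almost every point of its singular part, its density lies in the kernel of the principal symbol at some real covector $\xi\ne0$. For the system $dT=0$, the density $\tau$ thus satisfies $\xi\wedge\tau=0$. Hence $\tau\wedge\tau=0$, and $\tau$ has rank one.
\end{proof}

\noindent{\it Proof of Theorem \ref{varifold}:\/}
The condition is necessary because $V\mapsto T_V$ is continuous. We prove sufficiency in two steps.

Suppose first that $T_V=\al$ is a K\"ahler form. Over $U_i$ we can write $V=dx\,V_x(dH)$, where $dx$ is Lebesgue measure. Let $A_x$ denote area for the constant metric $\om(x)$ on $\C^m$. For a continuous function $\Phi$ on $\G$, put
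$$F_\Phi(x,D)=\int_D\rho(z)\,\Phi(x,T_zD)\,dA_x(z).$$
The integral of $A_x|_{H+t}$ over $t\in H^\perp$ is $a(x,H)$ times Lebesgue measure, with $a$ positive and continuous. Let $\La$ be the field whose divisor at $x$ is the Poisson process $\Pi_{\sigma_x}$, where $\sigma_x=V_x/a(x,\cdot)$. Then
\begin{equation}\label{campbell}
\E\big(F_\Phi(x,D)\,|\,x\big)=\int\Phi(x,H)\,V_x(dH).
\end{equation}
Taking $\Phi(x,H)=\phi(H)$ for forms $\phi$, we see that $\theta(D)=\al(x)$. Let $Z_N$ be the hypersurfaces given by Proposition \ref{core}.

Now let $\Phi\ge0$ be supported over a compact subset of $U_i$. The function $F_\Phi$ is continuous on the set of pairs $(x,D)$ for which $D$ is a divisor on $B(0,2)$. Indeed, if $(x_j,D_j)\to(x,D)$, then every limit of the varifolds of the $D_j$ in this ball has current $D$, and Lemma \ref{unique} identifies it.

Since $Z_N$ has area $O(N)$, Fubini's theorem and uniform continuity give
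$$\frac1NV_{Z_N}(\Phi)=\int_{U_i}F_\Phi(x,Z_N^x)\,dx+o(1).$$
By Fatou's lemma and \eqref{campbell}, $\liminf\frac1NV_{Z_N}(\Phi)\ge V(\Phi)$. So every limit point of $\frac1NV_{Z_N}$ dominates $V$. It has the same total mass as $V$, namely $\int_M\om^m/(m-1)!$, and hence equals $V$.

For the general case, it suffices to approximate $V$ by varifolds whose currents are K\"ahler forms in $c_1(L)$. Put $T=T_V$. The Lebesgue decomposition on $M$ splits $V$ as $V'+V''$, with $T_{V'}=T_\ac$ and $T_{V''}=T-T_\ac$. Take $\al_j$ as in \eqref{acpart}. If $\eta_j\to0$ slowly enough, then
$$\al_j':=(1-\eta_j)\al_j+\eta_j\om\ \ge\ (1-\eta_j)\,T_\ac$$
on sets $E_j$ whose volume tends to $1$. Let $t_j=(1-\eta_j){\bf 1}_{E_j}$. The form $\al'_j-t_jT_\ac$ is semipositive, so its spectral decomposition defines a varifold $V_j''$ with this current.

The varifold $t_jV'+V_j''$ has current $\al'_j$, and $t_jV'\to V'$ in total variation. Every limit point of $V_j''$ has current $T-T_\ac$, and so equals $V''$ by Lemma \ref{unique}. Thus $t_jV'+V_j''\to V$.\qed

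\bigskip\noindent{\it Proof of Corollary \ref{calibration}:\/}
By Theorem \ref{varifold} and compactness, the limit exists and equals the minimum of $V(\Phi)$ over the varifolds $V$ for which $T_V$ is closed and lies in $c_1(L)$. These varifolds all have mass $M_0=\int_M\om^m/(m-1)!$. By the $\partial\dbar$-lemma and duality, the condition on $T_V$ says that $(T_V,\phi)=\int_M\om\wedge\phi$ for all real $(m-1,m-1)$-forms $\phi$ with $dd^c\phi=0$.

Applying the minimax theorem to the compact convex set of all varifolds of mass $M_0$, we find that the minimum equals
$$\sup_{dd^c\phi=0}\Big(\int_M\om\wedge\phi+M_0\,\min_\G\,(\Phi-\phi)\Big).$$
The form $\om^{m-1}/(m-1)!$ takes the value $1$ on every complex hyperplane. Adding a constant multiple of it to $\phi$ does not change the expression in parentheses. We may therefore assume that $\min_\G(\Phi-\phi)=0$, which gives the stated formula.\qed

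\end{document}
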